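\documentclass[11pt]{article}
\usepackage[a4paper,margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\DeclareMathOperator{\divv}{div}
\DeclareMathOperator{\curl}{curl}
\newcommand{\D}{\mathcal D}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Nc}{\mathcal N}
\newcommand{\A}{\mathbf A}
\newcommand{\um}{\underline m}
\newcommand{\pt}{\partial_\vartheta}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\title{Self-similar blow-up for the two-dimensional isentropic compressible Navier--Stokes equations with constant viscosities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We construct backward self-similar solutions of the unforced compressible Navier--Stokes equations in the plane whose density blows up at one point. The viscosities are constant, with any sufficiently large ratio of bulk to shear viscosity. The pressure is $a\rho^\gamma$, with any $\gamma\ge1$ sufficiently close to $1$. The solutions are classical and have locally finite energy. Their density decays at infinity and vanishes only at the centre. Cutting them off gives finite-energy blow-up in the half-plane, under a smooth compactly supported force that vanishes near the singular point. The profile is not radial: the Reynolds stress of a weak rotating vorticity wave sustains the collapse.
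\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{Background and motivation}
We study the system
\begin{equation}\label{NS}
\begin{cases}
\rho_t+\divv(\rho\mathbf u)=0,\\
(\rho\mathbf u)_t+\divv(\rho\mathbf u\otimes\mathbf u)-\mu\Delta\mathbf u-(\mu+\lambda)\nabla\divv\mathbf u+\nabla(a\rho^\gamma)=\rho\,\mathbf f_{\rm ext}
\end{cases}
\end{equation}
in two space dimensions, with constants $a,\mu>0$, $\mu+\lambda\ge0$ and $\gamma\ge1$. Planar incompressible viscous flows stay regular for all time, and it is natural to ask whether the same holds for \eqref{NS}. A strong solution persists as long as its density is bounded \cite{SZ}, so the question is whether the density can blow up.

Large data give global weak solutions \cite{Lions,FNP}. Global solutions with bounded density are known under smallness conditions \cite{MN,Hoff,LX,LS}. For large data, such bounds have come from strengthening the bulk viscosity. One way is to take $\lambda=\rho^b$, as proposed by Vaigant and Kazhikhov \cite{VK}; the exponent $b=1$ has recently been reached \cite{FHL,LLY}. Another is to keep $\lambda$ constant but large in terms of the data. This was done by Danchin and Mucha \cite{DM17,DM23}, and by Wang, Wu and Zhong \cite{WWZ} in the half-plane with vacuum. These results leave open what happens when $\lambda$ is fixed first.

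In three dimensions, Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS} proved that the density can blow up; see also \cite{BCG,CGSS}. Their solutions follow radial Euler implosions that are fast enough to make viscosity negligible. The planar Euler implosions of \cite{MRRS,CCSV} are too slow for this. The earlier negative results for \eqref{NS} that we know of are of other kinds. Those of \cite{Xin,LuoXin} rest on compactly supported density, and that of \cite{Vai} uses a singular force. Lei and Xin \cite{LeiXin} gave an explicit solution that is self-similar for the scaling of \eqref{NS}, and asked for physically more reasonable profiles. Nonexistence results for backward self-similar solutions can be found in \cite{GIL}.

We show that the planar system has interior point singularities, however large the bulk viscosity is.

\subsection{Main results}
Let $Q_\varphi$ denote rotation by the angle $\varphi$, and put
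\[
\alpha=\frac{\gamma-1}{\gamma+1},\qquad \beta=\frac{\gamma+1}{2\gamma},\qquad \kappa=\frac1\gamma ,
\]
so that $(1+\alpha)\beta=1$ and $(1-\alpha)\beta=\kappa$. For $t<0$ we consider
\begin{equation}\label{ansatz}
\rho=|t|^{-\kappa}\Theta(\xi),\qquad \mathbf u=|t|^{\beta-1}Q_{-\Omega\log|t|}U(\xi),\qquad \xi=|t|^{-\beta}Q_{\Omega\log|t|}\mathbf x .
\end{equation}

\begin{theorem}\label{t1}
For every integer $n\ge2$ there is $K_n>0$ with the following property. If $\lambda\ge K_n\mu$, then there is $\gamma_0>1$, depending only on $\lambda/\mu$, such that for all $a>0$ and $\gamma\in[1,\gamma_0]$ system \eqref{NS} with $\mathbf f_{\rm ext}=0$ has a classical solution \eqref{ansatz} on $\mathbb R^2\times(-\infty,0)$. The profile satisfies
\[
(\Theta,U)\in C^n(\mathbb R^2)\cap C^\infty(\mathbb R^2\setminus\{0\}),\qquad \Theta(0)=0,\qquad \Theta(\xi)>0\ \text{ for }\xi\neq0 .
\]
For $|\xi|\ge1$ and some constant $C$,
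\begin{equation}\label{far}
C^{-1}\le|\xi|^{\frac2{\gamma+1}}\Theta\le C,\qquad |\xi||\nabla\log\Theta|\le C,\qquad |U|+|\xi||\nabla U|\le C|\xi|^{-\alpha}.
\end{equation}
In particular $\|\rho(t)\|_{L^\infty}=c|t|^{-1/\gamma}$ with $c>0$, while the energy in each ball stays bounded as $t\to0$.
\end{theorem}

The second result puts this singularity in the setting of \cite{WWZ}.

\begin{theorem}\label{t2}
Let $n,\mu,\lambda,a,\gamma$ be as in Theorem \ref{t1}, and let $\tilde\rho>0$ and $\mathbf x_0\in\mathbb R^2_+$. There are $T>0$, a force $\mathbf f_{\rm ext}\in C_c^\infty(\mathbb R^2_+\times\mathbb R)$ vanishing for $\mathbf x$ near $\mathbf x_0$, and a $C^n$ solution of \eqref{NS} on $\mathbb R^2_+\times[0,T)$ such that $(\rho,\mathbf u)=(\tilde\rho,0)$ outside a fixed compact subset of $\mathbb R^2_+$, $\rho>0$ for $\mathbf x\ne\mathbf x_0$, and
\[
\lim_{t\to T}(T-t)^{1/\gamma}\|\rho(t)\|_{L^\infty}\in(0,\infty).
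\]
\end{theorem}

\begin{remark}
The solution in Theorem \ref{t2} has finite energy and satisfies both the slip and the no-slip condition. The same proof works in any planar domain and on the torus. There is no conflict with \cite{DM17,DM23,WWZ}, where $\lambda$ is chosen after the data.
\end{remark}

\begin{remark}
The force is used only to cut off the tail \eqref{far}, whose total energy is infinite. We do not prove blow-up with zero force and finite total energy at the same time, nor with strictly positive density. The number $\gamma_0-1$ that we obtain is very small.
\end{remark}

\subsection{Strategy of the proof}
We start from a radial collapse at a large Mach number $M$. In the variable $\xi$ it consists of an almost empty disc of radius $M$, a layer of gas, a strong viscous shock, and a dense exterior. As $M\to\infty$ this structure is described by a planar ODE (Lemma \ref{l-planar}).

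Behind the shock the flow crosses a sonic circle, where one solvability condition $J=0$ must hold. Curvature gives $J\approx-1/M$, so the radial flow just fails to be a solution. A vorticity wave of amplitude $\epsilon$ corrects this. Its crests turn towards the radial direction as the gas converges. Its radial Reynolds stress therefore increases outwards, which adds a positive multiple of $\epsilon^2$ to $J$. The wave needs no force, because it is produced when a small density modulation passes through the shock.

The parameters are ordered so that crude estimates suffice. If $L$ is the compression ratio of the shock, all linear problems are solved with losses $e^{CL}$, whereas the shock itself contributes only $e^{-cL\log L}$ to $J$. We choose $\log M$ between $L$ and $L\log L$ and apply a fixed point theorem.

Several ideas come from elsewhere. Supplying a missing stress by oscillations goes back to convex integration \cite{DS}. It also drives OpenAI's forced blow-up for three-dimensional incompressible flow, for which see \cite{LR}. Waves of our type go back to Kelvin \cite{CC}. The rotating form of self-similarity is attributed to Perelman; see \cite{PV}. The linear estimates use the effective viscous flux \cite{Hoff,Lions}.

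Section \ref{s2} derives the equations and studies two ODEs. Section \ref{s3} contains the estimates. The theorems are proved in Sections \ref{s4} and \ref{s5}.

\section{Preliminaries}\label{s2}
\subsection{Parameters and profile equations}
By scaling we assume $a=1$ and $2\mu+\lambda=1$, so that $\mu$ is small. Define a large number $L$, and further parameters, by
\begin{gather*}
\sigma=e^{-L},\quad \ell=(\log L)^{1/4},\quad \mu=\ell^2\sigma^2,\quad k=\ell/\sigma,\quad E=e^{\sqrt L},\\
N=\lceil ke^{\ell L}\rceil,\quad M=N/k,\quad \Omega=1/M,\quad \eta=M^{-0.8},\quad \gamma_0=1+M^{-2}.
\end{gather*}
In Sections \ref{s2} and \ref{s3}, the constants $c,C$ and those implied by $\lesssim$ and $\sim$ are absolute, and $o(1)$ refers to $L\to\infty$. We write $X\lessapprox Y$ for $X\le e^{CL}Y$. Note that
\[
\mu k^2=\ell^4=\log L,\qquad e^{CL}=M^{o(1)},\qquad e^{-cL\log L}\le M^{-2}.
\]

With $\Theta=e^q$, the ansatz \eqref{ansatz} turns \eqref{NS} into
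\begin{equation}\label{profile}
\D_Uq+\divv U+\kappa=0,\qquad e^q\A=\nabla(\divv U-e^{\gamma q})+\mu\nabla^\perp\curl U,
\end{equation}
where $\D_U=(\beta\xi-\Omega\xi^\perp+U)\cdot\nabla$ and $\A=\D_UU+\Omega U^\perp+(1-\beta)U$.

We use polar coordinates $(r,\theta)$ and polar components. All functions are $2\pi$-periodic in $\vartheta=N\theta$. A bar denotes the angular mean, $\mathbb P$ removes that mean, and a prime denotes $\partial_r$. Write
\[
q=\bar q+\delta,\qquad U=\bar U+w,\qquad \bar U=(\bar u,\bar v),\qquad w=(w_r,w_\theta).
\]
For the mean flow we set
\begin{gather*}
R=e^{\bar q},\qquad P=R^\gamma,\qquad W=\beta r+\bar u,\qquad g=-\bar u'-\alpha\bar u/r,\\
G=g-(1-\alpha)W/r,\qquad \bar\omega=(r\bar v)'/r,\qquad B=W\bar\omega-\kappa\bar v .
\end{gather*}
Then $\divv\bar U=-\kappa-G$. The acceleration and the transport operator of $\bar U$ are
\[
\A_1=\Big(-Wg-\frac{\alpha\bar u^2+\bar v^2}r,\ B\Big),\qquad \D=W\partial_r+N\Big(\frac{\bar v}r-\Omega\Big)\pt .
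\]

We solve two systems with given data $f_1,f_2,f_3,\mathbf f,h,b$. The \emph{mean system} is
\begin{gather}
W'=1-g-\frac{\alpha W}r,\qquad W\bar q'=G+f_1,\qquad (P+G)'=R\Big(Wg+\frac{\alpha\bar u^2}r-f_2\Big),\label{rad}\\
\mu\bar\omega'=R(B+f_3).\label{swirl}
\end{gather}
The last equation of \eqref{rad} can be written as
\begin{equation}\label{geq}
g'=Hg+S-Rf_2-\gamma Pf_1/W,
\end{equation}
\[
H=RW-\frac{\gamma P}W-\frac{1-\alpha}r,\qquad S=\frac1r\Big(\alpha R\bar u^2+(1+\alpha)P-(1-\alpha^2)\frac{\bar u}r\Big).
\]
The \emph{oscillatory system} is linear:
\begin{equation}\label{lin}
\begin{cases}
\Lc w+\delta\A_0=R^{-1}(\nabla F+\mu\nabla^\perp\omega)+\mathbf f,\\
\D\delta+\mathbb P(b\,\pt\delta)+Gw_r/W+\divv w=h,\qquad \delta|_{r=M}=\delta_0 .
\end{cases}
\end{equation}
Here $\omega=\curl w$, $F=\divv w-\gamma P\delta$,
\[
\Lc w=\D w+\Omega w^\perp+(1-\beta)w+w\cdot\nabla\bar U,\qquad \A_0=(-Wg_*,0),
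\]
and $g_*$ is defined in Lemma \ref{l-planar}. In $\Lc w$, the operator $\D$ acts on Cartesian components.

Put $\zeta=w_r/(W+w_r)$ and
\begin{align*}
\mathbf n&=(e^\delta-1)(\A_1+\Lc w)-\delta\A_0+e^\delta w\cdot\nabla w+R^{-1}\nabla\big(P(e^{\gamma\delta}-1-\gamma\delta)\big),\\
n_0&=\zeta\divv w+G(w_r/W-\zeta).
\end{align*}
Multiply the first equation of \eqref{profile} by $1-\zeta$ and the second by $R^{-1}$, and separate the means. This shows that \eqref{rad}, \eqref{swirl} and \eqref{lin} imply \eqref{profile} for $r>0$, provided that
\begin{equation}\label{close}
\begin{gathered}
b=N\Big((1-\zeta)\frac{w_\theta}r-\zeta\Big(\frac{\bar v}r-\Omega\Big)\Big),\qquad h=\mathbb Pn_0,\qquad f_1=\overline{n_0-b\,\pt\delta},\\
\mathbf f=-\mathbb P\mathbf n,\qquad f_2=\overline{n_r}-\bar v^2/r,\qquad f_3=\overline{n_\theta}.
\end{gathered}
\end{equation}

\subsection{The planar profile and the wave amplitudes}
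In this subsection the variable is $m\in(0,\infty)$, and a dot denotes $d/ds$ with $s=\log m$.

\begin{lemma}\label{l-planar}
There are smooth functions $R_*>0$ and $g_*\ge0$ such that, with $W_*=m/R_*$,
\begin{equation}\label{planar}
\dot R_*=g_*R_*,\qquad \dot g_*=R_*(W_*^2-1)g_*+O(e^{-cL\log L})\mathbf 1_{[L^{2/3},2L^{2/3}]}(m),
\end{equation}
and the following hold.
\begin{enumerate}
\item[(i)] $W_*(0+)=\sigma$. For $m\le1$ we have $W_*=(1+O(\sigma))(m+\sigma)$, $g_*W_*\sim\sigma$ and $R_*+g_*=1+O(\sigma m)$.
\item[(ii)] There is $m_1\sim\sqrt L$ such that $|R_*-1|\le C/L$ and $g_*\le2$ on $[1,m_1]$. After $m_1$, the function $R_*$ reaches $m_1^2/4$ within an $s$-interval of length $CL^{-1}\log L$. On $[2m_1,2L^{2/3}]$ we have $W_*\le1/2$.
\item[(iii)] $R_*+g_*\le CL$, and each $s$-derivative of $g_*$ is bounded by a power of $L$. For $m\ge2L^{2/3}$ we have $g_*=0$ and $R_*=R_\infty\sim L$.
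\end{enumerate}
\end{lemma}

\begin{proof}
We drop the stars. Take the solution of the exact system with $W\to\sigma$ and $g\to1$ as $m\to0$. It is an orbit in the unstable manifold of the point $(m,W,g)=(0,\sigma,1)$. With $\Pi=R+g$,
\[
\dot\Pi=mgW=\frac{m^2\dot R}{R^2},\qquad (W-m)^{\displaystyle\cdot}=-(\Pi-1)W,\qquad (\log gW)^{\displaystyle\cdot}=mW-(\Pi-1).
\]
For $m\le1$ these identities give in turn $\Pi\ge1$, $W\le m+\sigma$, $gW\lesssim\sigma$ and $\Pi-1\lesssim\sigma m$. Then (i) follows.

Define $m_1$ by $\Pi(m_1)=2$. On $[1,m_1]$ we have $1/2\le R\le2$, so
\[
c\sigma m^{-1}e^{m^2/4}\le d\Pi/dm=gW\le C\sigma e^{m^2}.
\]
Thus $m_1^2\sim L$. Since $dR\le4m^{-2}d\Pi$, we also get $R_1:=R(m_1)=1+O(1/L)$.

For $m\ge m_1$ we have $\Pi\ge2+m_1^2(1/R_1-1/R)$. As long as $R\le m_1^2/4$, this gives
\[
\dot R\ge R/2+m_1^2(R-R_1)/4 ,
\]
which proves the second claim of (ii). On $[m_1,2m_1]$ we have $\Pi\le2+4m_1^2/R_1\le CL$.

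On $[2m_1,2L^{2/3}]$ we have $W\le4m/m_1^2\le1/2$, so $\dot g\le-\frac34Rg$. Hence $R+\frac43g$ decreases, and $g\le e^{-cL\log L}$ for $m\ge L^{2/3}$. We cut $g$ off on $[L^{2/3},2L^{2/3}]$ and continue $R$ by $\dot R=gR$.
\end{proof}

Let $\chi_0(m)$ increase smoothly from $0$ for $m\le1$ to $1$ for $m\ge2$. Put $\nu_*=\ell^4(1+W_*^{-2})/R_*$, and solve
\begin{equation}\label{amp}
\dot z=(g_*-\nu_*)z+\chi_0g_*W_*d,\qquad \dot d=-R_*d-\chi_0\frac{g_*\psi}{W_*},\qquad \psi=\frac z{1+W_*^{-2}},
\end{equation}
with $z=0$ and $d=1$ at $m=1$. The functions $d$ and $\psi$ will be the amplitudes of $\delta$ and $w_r$. Let
\[
\mathcal W=\{L^{-1/4}\le m/R_\infty\le L^{1/4}\}.
\]

\begin{lemma}\label{l-amp}
For $m\le1$ we have $z=0$ and $W_*d\sim1$. For $m\ge1$ we have $|z|+W_*|d|\lesssim(mR_*)^2$. On $\mathcal W$ we have $|d|\le e^{-L}$ and $L^{-C}\le\psi,\dot\psi\le L^C$.
\end{lemma}

\begin{proof}
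The first two claims follow from Lemma \ref{l-planar}(i), the identity $\dot W_*=(1-g_*)W_*$ and Gronwall's inequality. The bound for $d$ on $\mathcal W$ holds because $\dot d=-R_\infty d$ for $m\ge2L^{2/3}$.

For $m\ge2$ the function $p=z+W_*d$ satisfies
\[
\dot z=g_*p-\nu_*z,\qquad \dot p=-(R_*-1)p+\Big(\frac{g_*}{1+W_*^2}+R_*-1-\nu_*\Big)z ,
\]
with $p(2)=1+O(\sigma)$ and $0\le z(2)\lesssim\sigma$. For $m\ge1$ we have $1+\nu_*\le C_1\log L$, because $R_*\lesssim m^2$. Define $m_2$ by $R_*(m_2)=C_1\log L$.

Suppose that $1/2\le p\le2$. Then $z\ge0$, with $z\lesssim1/L$ on $[2,m_1]$ and $z\lesssim\log L$ on $[m_1,m_2]$. The second interval has $s$-length $O(L^{-1}\log L)$, and $g_*/W_*^2\lesssim R_*^2$ on it. So $p$ varies by at most $(\log L)^C/L$ on $[2,m_2]$, and the assumption on $p$ persists there. It follows that $z(m_2)\ge1$.

Beyond $m_2$ the off-diagonal coefficients are nonnegative. Hence $p,z\ge0$ and $\dot z\ge-\nu_*z$. Since $\int_{m_2\le m\le L^2}\nu_*\,ds\lesssim\log L$, we get $z\ge L^{-C}$ on $\mathcal W$. Finally, on $\mathcal W$,
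\[
\frac{\dot\psi}\psi=\frac2{1+W_*^2}-\nu_*\ge\frac1{1+W_*^2}.\qedhere
\]
\end{proof}

\subsection{Weights and norms}
Put $y=r/M$. We regard $m$, and all functions of $m$, as functions of $r$ through $M\log y=\int_0^sW_*\,ds$. Thus $dr=yW_*\,ds$, and $m=1$ at $r=M$. The sonic radius $r_h$ is given by $m=R_\infty$. We set
\[
\tau=\max(1,y)^{1+\alpha},\qquad k_r=N/r=k/y,\qquad \um=\min(m,1),\qquad \hat W=W_*(\min(m,E)).
\]
The three zones are $\mathrm I=\{m\le1\}$, $\mathrm{II}=\{1\le m\le E\}$ and $\mathrm{III}=\{m\ge E\}$. Let $\phi$ be the continuous weight equal to $m^{1/4}$ in I, to $(mR_*/R_*(1))^{-\Lambda}$ in II, and to a constant in III. The absolute constant $\Lambda\ge3$ is fixed in Lemma \ref{l-energy}.

Let $|f|_j$ be the $H^j(d\vartheta)$ norm on a circle, and define
\[
\|f\|^2=\int_0^\infty|f|_1^2\,\frac{\phi^2\,dr}{\tau\,y\min(W_*,M)},\qquad \|f\|_Y=\|\tau^2k_rf\| .
\]
Then $\|1\|\lessapprox1$. Functions and vector fields of zero mean satisfy $k_r|f|_j\lesssim|\nabla f|_j$. We use this Poincar\'e inequality without further comment.

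\section{\textit{A priori} estimates}\label{s3}
Let $\mathcal K$ be the set of data $(\epsilon,f_1,f_2,f_3,\mathbf f,h,b)$, with $f_i$ radial and $\mathbf f,h$ of zero mean, such that
\begin{equation}\label{K}
\begin{gathered}
0\le\epsilon\le M^{-0.49},\qquad \tau|f_1|\le M^{-0.9}\um^{1/4},\qquad \tau|b|_2\le M^{-0.4}\um^{1/4},\\
\|f_2\|_Y+\|\mathbf f\|_Y+\|\tau\um^{-1/2}\pt h\|\le M^{-0.9},\qquad \|f_3\|_Y\le M^{-0.97}.
\end{gathered}
\end{equation}
We allow $g$ to jump at $r_h$, and write $J=g(r_h+)-g(r_h-)$.

\begin{proposition}\label{p}
Each element of $\mathcal K$ determines a solution of \eqref{rad} for $r\ne r_h$, of \eqref{swirl}, and of \eqref{lin} with $\delta_0=\epsilon\cos\vartheta$. The new data computed from this solution by \eqref{close} satisfy \eqref{K}. If they coincide with the old data, then
\begin{equation}\label{Jsign}
J<0\ \text{ when }\epsilon=0,\qquad J>0\ \text{ when }\epsilon=M^{-0.49}.
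\end{equation}
\end{proposition}

The proof rests on five lemmas, in all of which \eqref{K} is assumed.

\begin{lemma}\label{l-rad}
System \eqref{rad} has a solution for $r\neq r_h$, with $W$ and $R$ continuous, such that
\begin{gather*}
R=(1+O(\eta))R_*\tau y^{-2},\qquad \tau|g-g_*|\le\eta,\qquad \|W(g-g_*)\|_Y\le\eta,\\
W=(1+O(\eta))yW_*\ \text{ in }\mathrm I\cup\mathrm{II},\qquad W\sim y\min(W_*,M),\qquad -\bar u\sim M\min(y,y^{-\alpha}).
\end{gather*}
It is unique in the classes used in the proof.
\end{lemma}

\begin{proof}
\emph{Step 1: $m\le c_0\sigma$, with $c_0$ small.} Put
\[
Y_1=\log\frac W{yW_*},\qquad Y_2=\log\frac{yRW}m,\qquad Y_3=P+G-R_*-g_*+\frac{2\sigma}M .
\]
Then \eqref{rad} becomes
\begin{align*}
\dot Y_1&=e^{-Y_1}\big(1-g_*-Y_3+P-R_*-2(W_*e^{Y_1}-\sigma)/M\big)-(1-g_*),\\
\dot Y_2&=e^{-Y_1}(1+f_1)-1,\\
\dot Y_3&=mW_*(e^{Y_2}g-g_*)+yW_*R(\alpha\bar u^2/r-f_2),
\end{align*}
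where $R=R_*y^{-2}e^{Y_2-Y_1}$. Here $1-g_*$ and $R_*$ are $O(m/\sigma)$, and $y^{-1}\lesssim m^{-2\sigma/M}$.

The right side is the nilpotent linear map $(-Y_3,-Y_1,0)$ plus a remainder. After integration from $s=-\infty$, the remainder has a small Lipschitz constant in the norm $\sup(m/\sigma)^{-1/4}|Y|$. Its value at $Y=0$ has norm $\lessapprox M^{-0.9}$. A contraction gives $|Y|\lessapprox M^{-0.9}m^{1/4}$.

\emph{Step 2: $c_0\sigma\le m\le R_\infty$.} We use the unknowns $(Y_1,Y_2,g-g_*)$ and equation \eqref{geq}. The terms absent from the exact planar system have integral $\lessapprox M^{-0.9}$. For small deviations, the planar system has a one-sided Lipschitz constant bounded by a multiple of
\[
1+g_*+(mW_*+R_*)g_*+R_*(W_*^2-1)_+ .
\]
Its integral in $s$ is at most $CL$. Indeed, the middle terms integrate to increments of $\log R_*$, $R_*+g_*$ and $R_*$, and the last term is $O(m^2)$ and vanishes for $2m_1\le m\le R_\infty$. By Gronwall's inequality the deviation stays $\lessapprox M^{-0.9}$.

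\emph{Step 3: $r>r_h$.} The functions $\hat u=y^\alpha\bar u$ and $\hat q=\bar q+(1-\alpha)\log y$ satisfy
\begin{equation}\label{hat}
\hat u'=-y^\alpha g,\qquad W\hat q'=g+f_1 .
\end{equation}
Suppose that they stay within $\eta$ of their values at $r_h$. Then $W\sim1+r-r_h$ and $RW\gtrsim L$. Also $H\ge RW/2$ where $W\ge2$, and $|H|\lesssim L$ where $W\le2$. The only solution of \eqref{geq} of polynomial growth is
\[
g(r)=\int_r^\infty e^{-\int_r^{r'}H}\big(Rf_2+\gamma Pf_1/W-S\big)\,dr' .
\]
The kernel is $\lessapprox\exp(-\frac12\int_r^{r'}RW)$, and the logarithmic derivatives of all weights are $o(RW)$. Since $\alpha M^2\le1$, we have $S\sim L/(r\tau)$, so $\|S/R\|_Y\lessapprox1/M$. Schur's test and the Cauchy--Schwarz inequality give
\[
\|Wg\|_Y+\sup\tau|g|\lessapprox M^{-0.9}\qquad\text{on }(r_h,\infty).
\]
Moreover $\int y^\alpha|g|\,dr\lessapprox\|Wg\|_Y$. Hence \eqref{hat} returns functions $(\hat u,\hat q)$ of total variation $\lessapprox M^{-0.9}$. Differentiating the kernel shows that this map has Lipschitz constant $\lessapprox M^{-0.9}$ in the supremum norm. Its fixed point has the stated properties.
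\end{proof}

\begin{lemma}\label{l-swirl}
Equation \eqref{swirl} has a unique solution of polynomial growth with $\bar v/r$ and $\bar\omega$ bounded near $0$. It satisfies
\[
\sup\frac{\tau|\bar v|}{y+W}+\sup\tau|\bar\omega|+\|B\|_Y\lessapprox\|f_3\|_Y .
\]
\end{lemma}

\begin{proof}
Let $r_0$ correspond to $m_0=\ell^{3/4}\sigma$. For $r\le r_0$ the equation reads
\[
\bar\omega=\frac{2c_1}M+\frac1\mu\int_0^rR(B+f_3)\,dr,\qquad \bar v=\frac1r\int_0^rr\bar\omega\,dr ,
\]
with $c_1$ free. Since $yR\,dr\sim dm$, the resulting map for $B/y$ has Lipschitz constant $O(m_0^2/\mu)=o(1)$ in the supremum norm. Thus, up to errors $\lessapprox\|f_3\|_Y$,
\begin{equation}\label{in}
\bar v(r_0)=(1+o(1))c_1,\qquad B(r_0)=-(1+o(1))c_1 .
\end{equation}

For $r\ge r_0$ let $v_h=y^{-1}\exp(\kappa\int_M^rdr/W)$. Lemma \ref{l-rad} gives $v_h\sim R_*W/\tau$. The equation becomes
\[
W\Big(\frac{\bar v}{v_h}\Big)'=\frac B{v_h},\qquad B'=\Big(\frac{RW}\mu+\frac{W'-\kappa}W\Big)B+\frac{RW}\mu(f_3+\Gamma\bar v),
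\]
where $\Gamma=\kappa\mu(W'-\kappa+W/r)/(RW^2)$. The coefficient of $B$ is $(1+o(1))RW/\mu$. Integrating from infinity, we see that $-B(r)$ is an average of $(1+o(1))(f_3+\Gamma\bar v)$ over larger radii. We have
\[
|\Gamma|v_h\lesssim\Gamma_1:=\mu\sigma m^{-2}\mathbf 1_{\mathrm I}+\mu L^Cy\tau^{-2},
\]
and $\Gamma_1$ is comparable to a decreasing function. Furthermore,
\[
\frac{\Gamma_1}{v_h}(r_0)+\int_{r_0}^\infty\frac{\Gamma_1\,dr}{v_hW}\lesssim\frac{\mu\sigma}{m_0^3}+\frac{\mu L^C}{m_0}=o(1).
\]
So, for given $\bar v(r_0)$, the outer problem is solved by a contraction in $\sup|\bar v/v_h|$. The contribution of $f_3$ is estimated as in Step 3 above. We obtain $B(r_0)=o(1)\bar v(r_0)$, up to an error $\lessapprox\|f_3\|_Y$. Together with \eqref{in}, this determines $c_1$ and gives the bounds. For the bound on $\bar\omega$ in $r\ge r_0$ we use $\bar\omega=(B+\kappa\bar v)/W$.
\end{proof}

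We record some consequences of the last two lemmas:
\begin{equation}\label{facts}
\begin{gathered}
\mu k_r^2\tau/R\sim\ell^4/R_*,\qquad \tau P=R_*+o(1),\qquad P\lesssim R_*^{3/4}\ \text{ in }\mathrm I,\\
\tau|\nabla\bar U|\lesssim1+g_*,\qquad N|\bar v/r-\Omega|\lessapprox k_rW,\\
\|\bar v^2/r\|_Y\lessapprox M^{-0.94},\qquad \|\A_1-\A_0\|_Y\lesssim\eta .
\end{gathered}
\end{equation}

For the oscillatory system we put
\[
Z=k\hat W\pt\delta,\qquad \mathfrak h=(g_*+R_*^{-3/2})^{1/2},\qquad \Nc=\|\mathbf f\|_Y+\|\tau k\hat W\pt h\|+k|\delta_0|_2 .
\]
In the next two lemmas, $\mathbf f,h,\delta_0$ are arbitrary data of zero mean.

\begin{lemma}\label{l-energy}
System \eqref{lin} has a unique solution of zero mean for which the norm $X$ defined below is finite. It satisfies
\[
X+\|\mathfrak h\tau\nabla w\|+\|Z\|+\sup_{r\ge M}\phi|Z|_1+\|R^{-1}\nabla F\|_Y+\|\Lc w\|_Y\le L^C\Nc .
\]
\end{lemma}

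\begin{proof}
Let $\varpi=1+1/R_*$ and $\iota=(k\hat W)^{-1/2}$. In I we have $\iota^2\lesssim1/\ell$. Outside I we have $\iota\le k^{-1/3}$, so that $\iota$ absorbs every power of $L$ there.

The logarithmic $r$-derivatives of $r,\tau,W,\hat W,R,R_*,\phi,\mathfrak h$ are $O(\iota^2k_r)$ in I and $O(L^C\iota^2k_r)$ elsewhere. In particular they are $o(k_r)$. By the Poincar\'e inequality, terms in which $\nabla$ falls on a weight can therefore be absorbed.

Define $X=X_1+X_2+X_3$ and $X_0=\|\mathfrak h\tau\nabla w\|$, where
\begin{align*}
X_1&=\ell^2\|(\varpi/R_*)^{1/2}\tau k_r^{-1}\nabla\omega\|+\Lambda^{1/2}\|\mathbf 1_{\mathrm{II}}(1+g_*)^{1/2}\tau\omega\|,\\
X_2&=\|Z\|+\Lambda^{1/2}\|\mathbf 1_{\mathrm{II}}(1+g_*)^{1/2}Z\|,\qquad X_3=\ell^{-1}\|\iota R^{-1}\nabla F\|_Y .
\end{align*}
We claim that, with $C_2$ independent of $\Lambda$,
\begin{equation}\label{claim}
X_i\le(C_2\Lambda^{-1/2}+o(1))X+L^C\Nc,\qquad i=0,1,2,3 .
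\end{equation}
All pairings below are taken in $H^1(d\vartheta)$. The coefficients other than $b$ are radial, so they commute with $\pt$.

\emph{Step 1: velocity.} The identity $\int|\nabla w|^2=\int(\omega^2+(\divv w)^2)$, applied to $w$ times the weight, gives
\[
X_0\lesssim\|\mathfrak h\tau\omega\|+\|\mathfrak h\tau F\|+\|\mathfrak h\tau P\delta\| .
\]
The first term is $\lesssim(\Lambda^{-1/2}+\ell^{-2})X_1$. The others are $o(1)X$, by \eqref{facts} and the bounds
\begin{equation}\label{small}
|\delta|_2\lesssim\iota^2|Z|_1,\qquad \tau|F|_2\lesssim k^{-2}R_*\cdot\tau^2k_rR^{-1}|\nabla F|_1 .
\end{equation}

\emph{Step 2: density.} Since $\divv w=F+\gamma P\delta$,
\[
\D Z+(\gamma P-\D\log\hat W)Z+\pt(bZ)=k\hat W\pt\big(h-F-Gw_r/W\big).
\]
The term with $b$ contributes $O(|b|_2|Z|_1^2)$ to the energy identity, which is negligible. Up to the sources, $\frac12W\partial_r(\phi^2|Z|_1^2)$ thus equals $\phi^2|Z|_1^2$ times the rate
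\[
\D\log(\phi\hat W)-\gamma P+o(1)/\tau .
\]
In I this rate is $\frac14+1-g_*-R_*+o(1)=\frac14+o(1)$. In II it is at most $-\frac12\Lambda(1+g_*)$, and in III at most $-1/\tau$. Integrating inwards and outwards from $r=M$, we control $X_2^2+\sup_{r\ge M}\phi^2|Z|_1^2$.

The source containing $F$ is small by \eqref{small}. For the last source,
\[
\tau k\hat W|G\,\pt w_r|_1/W\lesssim(g_*+M^{-1/2})\,\tau|\nabla w|_1 .
\]
Hence $X_2\lesssim X_0+o(1)X_3+\Nc$, and the supremum obeys the same bound with $X_2$ added.

\emph{Step 3: vorticity.} The curl of the first equation of \eqref{lin} is
\[
\D\omega+(1+\divv\bar U)\omega-\mu\divv(R^{-1}\nabla\omega)=\curl(R^{-1}\nabla F+\mathbf f-\delta\A_0)-\divv(\bar\omega w).
\]
We test it with $\phi^2\tau^2\varpi\omega/(rW)$ against area measure. The first two terms produce the coefficient
\[
1+\divv\bar U-\tfrac12\D\log(\phi^2\tau^2\varpi).
\]
It is bounded below by $-C$ in I, by $\frac12\Lambda(1+g_*)$ in II, and by $-M^{-1/2}/\tau$ in III. For the last bound we use $1+\divv\bar U-\D\log\tau=-g-2\alpha\bar u/r$. Diffusion damps at the rate $\mu k_r^2/R\sim\ell^4/(\tau R_*)$, which dominates the negative parts. So the left side controls $X_1^2$.

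On the right, $|\curl(\delta\A_0)|_1\lesssim g_*|Z|_1$ contributes $C(\Lambda^{-1}+\ell^{-2})X_1X_2$. Next,
\[
\curl(R^{-1}\nabla F)=-\bar q'R^{-1}r^{-1}\partial_\theta F
\]
contributes $C\ell^{-3/2}X_1X_3$. After integration by parts, the other two terms contribute $(L^C\Nc+o(1)X_0)X_1$.

\emph{Step 4: effective viscous flux.} The divergence of the same equation is
\begin{align*}
(\D+1)F-\divv(R^{-1}\nabla F)={}&\divv\big(\mathbf f-\delta\A_0-w\cdot\nabla\bar U\big)+\mu\bar q'R^{-1}r^{-1}\partial_\theta\omega\\
&-\partial_i\bar U^j\partial_jw^i-\gamma P\big(\gamma(f_1-\divv\bar U)\delta+\D\delta\big).
\end{align*}
We replace $\D\delta$ using the second equation of \eqref{lin}, and test with $\iota^2\phi^2\tau^2k^2F/(R_*rW)$. The zeroth-order coefficient is $O(\Lambda(1+g_*)/\tau)$. This is negligible against the damping rate $k^2/(\tau R_*)$, so the left side controls $(\ell X_3)^2$.

A term $\divv\mathbf e$ on the right contributes $C\|\iota\mathbf e\|_Y\,\ell X_3$. Any other term $e$ contributes $C\|\iota\tau^2e\|\,\ell X_3$. By \eqref{facts},
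\[
\ell X_3\lesssim X_0+\ell^{1/2}X_1+X_2+L^C\Nc .
\]
This proves \eqref{claim}. We fix $\Lambda$ large and obtain $X_0+X\le L^C\Nc$. Repeating Step 4 without the factor $\iota^2$ bounds $\|R^{-1}\nabla F\|_Y$. The equation then bounds $\|\Lc w\|_Y$.

\emph{Step 5: existence and uniqueness.} Given $(\omega,F,\delta)$ with $X<\infty$, recover $w$ from its curl and divergence, one Fourier mode at a time. Insert these functions in the right sides of Steps 2--4, and solve the three scalar equations. The first is a transport equation with $r$ as time. The other two are coercive. They are solved on annuli with zero boundary values, followed by a passage to the limit.

The energy estimates hold for every solution of finite norm. Indeed, the drift term created by a cutoff at infinity has the good sign, and all other cutoff errors are bounded by tails of the norms.

By \eqref{claim} this procedure is a contraction. At its fixed point, the residual in the first equation of \eqref{lin} has zero mean, curl and divergence. Its Fourier modes are then multiples of $r^{\pm jN-1}$ with $j\ge1$. Our weights grow or decay at most like $r^{\pm o(N)}$, so the residual vanishes.
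\end{proof}

\begin{lemma}\label{l-point}
The solution of Lemma \ref{l-energy} satisfies
\[
\|k_r^{-1}\nabla\delta\|+\|\mathfrak h\tau k_r^{-1}\nabla^2w\|+\sup_r\big(\tau\um^{-1/2}|\nabla w|_1+|\delta|_2\big)\lessapprox\Nc+\|\tau\um^{-1/2}\pt h\| .
\]
\end{lemma}

\begin{proof}
The transport equation expresses $\partial_r\delta$ in terms of quantities already bounded. This gives the first bound. The second follows from the div--curl identity for $\nabla w$. In $\mathrm I\cup\mathrm{II}$ we have $k_rW\lessapprox1$ and $\um^{-1/2}\lessapprox\mathfrak h\phi$. The trace inequality on intervals of length $1/k_r$ therefore bounds $\um^{-1/2}|\nabla w|_1$ there.

In III, the polar components of $w$ satisfy
\[
y^{-\alpha}\D(y^\alpha w)=\Lc w+O(|w|/\tau).
\]
Pair this with $-k^2y^{2\alpha}\pt^2w$ and integrate in $dr/W$. Since $ky^\alpha=\tau k_r$, we get $\tau k_r|w|_2\lessapprox\Nc$. The same identity and \eqref{facts} then show that $\tau\partial_rw-\tau\Lc w/W$ is $\lessapprox\Nc$ in $|\cdot|_1$.

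Now take an interval of length $l=(k_r^2\tau W)^{-1}$. The mean square of $\tau\Lc w/W$ over it is $\lessapprox\Nc^2/(lk_r^2\tau W)=\Nc^2$. The squared oscillation of $\tau\partial_rw$ over it is $\lessapprox lk_r^2\tau W\Nc^2=\Nc^2$. Hence $\tau|\partial_rw|_1\lessapprox\Nc$.

It remains to bound $|\delta|_2$ in I. There $P$, $|b|_2$, $|h|_2$, $|F|_2$ and $|Gw_r/W|_2$ are integrable in $dr/W$, and $\int P\,dr/W\lesssim L$. We integrate the transport equation inwards and apply Gronwall's inequality.
\end{proof}

We next identify the wave. Let $\Phi=\vartheta+k\log m$, and let $\|\cdot\|_{\mathcal W}$ be the $L^2(dr\,d\vartheta)$ norm on $\mathcal W$.

\begin{lemma}\label{l-wave}
For data in $\mathcal K$ and $\delta_0=\epsilon\cos\vartheta$,
\begin{align*}
\|w_r-\epsilon\psi\cos\Phi\|_{\mathcal W}+\|\delta\|_{\mathcal W}+\|\divv w\|_{\mathcal W}&\le E^{-1/6}\epsilon+\eta,\\
\|w\|_{\mathcal W}+\|\Lc w\|_{\mathcal W}&\le L^C\epsilon+\eta .
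\end{align*}
\end{lemma}

\begin{proof}
Multiply $z,\psi,d$ by a cutoff that is supported in $1/E\le m\le E$ and equals $1$ on $2/E\le m\le E/2$. On this support we may replace the mean flow by the planar profile and drop $b$ and the curvature terms. The cost is $\lessapprox M^{-0.4}$. To this accuracy $\nabla\Phi=k(1/W_*,1)$ and $\D\Phi=0$. Set
\[
\delta^\sharp=d\cos\Phi,\qquad w^\sharp=-k^{-1}\nabla^\perp(\psi\sin\Phi)+\nabla\varphi .
\]
Here $\varphi$ solves $\Delta\varphi=R_*d\cos\Phi+k^{-1}p_1\sin\Phi$ up to an error that is $O(E^Ck^{-2})$, with gradient $O(E^Ck^{-1})$. It is found by dividing by $-|\nabla\Phi|^2$ and correcting once. The amplitude $p_1(m)$ is chosen below.

Then $\nabla\varphi$ and $\Lc\nabla\varphi$ are $O(E^C/k)$. Up to such terms, the residual in the first equation of \eqref{lin} is $\cos\Phi$ times
\[
\Big(\dot\psi-g_*\psi+\nu_*\psi-W_*g_*d,\ \ -\Big(\frac\psi{W_*}\Big)^{\displaystyle\cdot}+(1-\nu_*)\frac\psi{W_*}\Big)-\frac{p_1}{R_*}\Big(\frac1{W_*},1\Big).
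\]
We choose $p_1$ to cancel the component along $(1/W_*,1)$. The scalar product with $(1,-1/W_*)$ is $\dot z-(g_*-\nu_*)z-g_*W_*d$. The residual in the second equation is $(\dot d+R_*d+g_*\psi/W_*)\cos\Phi+O(E^C/k)$.

By \eqref{amp}, these expressions vanish except where $\chi_0\ne1$ or where the cutoff varies. Where $\chi_0\ne1$ we have $g_*\lesssim\sigma E$. Where the cutoff varies, Lemma \ref{l-amp} gives $\phi(|z|+W_*|d|)\lesssim E^{-1/4}$. So the residuals have $\Nc\le L^CkE^{-1/4}$.

The difference $(w-\epsilon w^\sharp,\delta-\epsilon\delta^\sharp)$ thus solves \eqref{lin} with $\delta_0=0$ and
\[
\Nc\le L^CkE^{-1/4}\epsilon+e^{CL}M^{-0.9}.
\]
On $\mathcal W$ we have $\phi\ge L^{-C}$. By Lemma \ref{l-energy} and \eqref{small}, the errors in $w$, $\Lc w$, $\delta$ and $F$ are at most $L^C\Nc/k$ in $\|\cdot\|_{\mathcal W}$. The claims now follow from Lemma \ref{l-amp}.
\end{proof}

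\begin{proof}[Proof of Proposition \ref{p}]
The solution is given by Lemmas \ref{l-rad}--\ref{l-energy}. All norms in Lemmas \ref{l-energy} and \ref{l-point} are $\lessapprox M^{-0.49}$. The spaces $H^1(d\vartheta)$ and $H^2(d\vartheta)$ are algebras, and $|\zeta|_2\lesssim|\nabla w|_1/(k_rW)$. With \eqref{facts}, the new data satisfy
\begin{gather*}
\tau|b|_2\lessapprox M^{-0.49}\um^{1/2},\qquad \tau|f_1|\lessapprox M^{-0.98}\um^{1/2},\\
\|\mathbf n\|_Y+\|\tau\um^{-1/2}\pt n_0\|\lessapprox M^{-0.98}.
\end{gather*}
The only linear term in $\mathbf n$ is $\delta(\A_1-\A_0)$, which is $\lessapprox\eta M^{-0.49}$. Since $\|\bar v^2/r\|_Y\lessapprox M^{-0.94}$, the bounds \eqref{K} are reproduced.

Now assume \eqref{close}. Let $r_-$ be the left end of $\mathcal W$, and put $\Psi=\exp(-\int_{r_h}^rH)$. On $\mathcal W$,
\[
\Psi\sim W_*^{R_\infty}e^{R_\infty(1-W_*^2)/2}.
\]
So $\Psi\le e^{-cL\log L}$ at both ends of $\mathcal W$, and $\Psi$ decays exponentially to the right of $\mathcal W$. Multiplying \eqref{geq} by $\Psi$ and integrating over $(r_-,\infty)$, we find
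\begin{equation}\label{J}
J=\int_{\mathcal W}\Psi\Big(Rf_2+\frac{\gamma Pf_1}W\Big)dr-J_0+O(M^{-2}),\qquad J_0=\int_{\mathcal W}\Psi S\,dr .
\end{equation}
Since $S\sim L/M$ on $\mathcal W$, we have $L^{-C}\le MJ_0\le L^C$.

Under \eqref{close} the first equation of \eqref{profile} holds. Its mean gives
\[
f_1=-\overline{w\cdot\nabla\delta}=-r^{-1}\big(r\,\overline{w_r\delta}\big)'+\overline{\delta\divv w}.
\]
On $\mathcal W$ we have $\A_0=0$. Up to an error $O(M^{-1.3})$ in $L^1(\mathcal W)$,
\[
f_2=\big(\overline{w_r^2}\big)'-\overline{w_r\divv w}+\overline{\delta(\Lc w)_r}+\frac{\gamma^2}{2R}\big(P\,\overline{\delta^2}\big)' .
\]
We insert these formulas in \eqref{J} and move the $r$-derivatives onto the radial coefficients. Those coefficients and their derivatives are $O(L^C)$, and the boundary terms are $O(M^{-2})$. Lemma \ref{l-wave} yields
\[
J=\epsilon^2J_1-J_0+O\big(E^{-1/7}\epsilon^2+M^{-1.2}\big),\qquad J_1=\frac12\int_{\mathcal W}\Psi R\,(\psi^2)'\,dr .
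\]
By Lemma \ref{l-amp}, $J_1\ge L^{-C}$. This proves \eqref{Jsign}.
\end{proof}

\section{Proof of Theorem \ref{t1}}\label{s4}
From now on $L$ is fixed, and constants may depend on it.

\emph{Existence.} With the weak and weak-$*$ topologies of the spaces in \eqref{K}, the set $\mathcal K$ is convex, compact and metrizable. Define $\mathcal T:\mathcal K\to\mathcal K$ by \eqref{close}, taking as the new $\epsilon$ the point of $[0,M^{-0.49}]$ nearest to $\epsilon-J$.

We check that $\mathcal T$ is continuous. Take a convergent sequence in $\mathcal K$. By the ODEs, $W,R,\bar v,\bar\omega$ are bounded in $H^1_{\rm loc}(0,\infty)$, and so is $g$ up to each side of $r_h$. Along a subsequence they converge locally uniformly, and $J$ converges. By Lemma \ref{l-point} we may also assume that $w$, $\nabla w$, $\delta$ and $\pt\delta$ converge in $L^2_{\rm loc}$, with local uniform bounds. Each product in \eqref{rad}--\eqref{close} contains at most one factor that converges only weakly. So we can pass to the limit, and uniqueness identifies the limit.

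By the Schauder--Tychonoff theorem, $\mathcal T$ has a fixed point. If $\epsilon=0$ there, then $J\ge0$. If $\epsilon=M^{-0.49}$, then $J\le0$. Both contradict \eqref{Jsign}. Hence $\epsilon$ is interior and $J=0$, and we have a solution of \eqref{profile} on $\mathbb R^2\setminus\{0\}$.

Lemmas \ref{l-rad}, \ref{l-swirl} and \ref{l-point}, together with the first equation of \eqref{profile}, give \eqref{far}. Near the origin they give
\[
|U|\le Cr,\qquad |\nabla U|+r|\nabla q|\le C,\qquad C^{-1}r^K\le\Theta\le Cr^K,\qquad K=M/\sigma-2 .
\]
So the equations for $(\Theta,U)$ hold in distributions across the origin.

\emph{Regularity.} Let $\tilde F=\divv U-\Theta^\gamma$ and $\tilde\omega=\curl U$. Then
\begin{equation}\label{boot}
\Delta\tilde F=\divv(\Theta\A),\qquad \mu\Delta\tilde\omega=\curl(\Theta\A),\qquad \D_Uq=-\kappa-\tilde F-e^{\gamma q}.
\end{equation}
Since $\Theta\A$ is locally bounded, $\tilde F,\tilde\omega\in C^{1/2}_{\rm loc}$. Hence $U\in C^{1,1/2}_{\rm loc}$, and then $\tilde F,\tilde\omega\in C^{1,1/2}_{\rm loc}$.

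Suppose that $U,\tilde F,\tilde\omega\in C^{j,1/2}$ away from $0$. The radial component $W+w_r$ of $\D_U$ is positive, and $q$ is smooth on the circle $r=M$. So the transport equation gives $q\in C^{j,1/2}$ away from $0$. The div--curl system and \eqref{boot} then raise $j$ by one. The profile is therefore smooth away from $0$.

The same induction works at the origin as long as $j+1<K$. By the $N$-fold symmetry, $\nabla U(0)$ commutes with rotations. In the variables $(\log r,\theta)$, the coefficients of $\D_U$ and the function $\tilde F$ thus tend to constants exponentially fast, in the $C^{j,1/2}$ norm of unit cylinders. It follows that $q-K\log r$ is bounded in that norm, so $\Theta\in C^{j,1/2}$ near $0$. Since $K\to\infty$ as $\lambda/\mu\to\infty$, the profile is of class $C^n$ when $K_n$ is large. \qed

\section{Proof of Theorem \ref{t2}}\label{s5}
Let $(\rho,\mathbf u)$ be the solution of Theorem \ref{t1}. We first show that all its derivatives are bounded on $\mathcal A\times[-1,0)$, for every compact annulus $\mathcal A\subset\mathbb R^2\setminus\{0\}$.

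By \eqref{far}, the functions $\rho$, $1/\rho$, $\nabla\rho$, $\mathbf u$ and $\nabla\mathbf u$ are bounded on such sets. Interior $L^p$ estimates for the momentum equation show that $\nabla\mathbf u$ is H\"older continuous there. In this section let $F=\divv\mathbf u-\rho^\gamma$ and $\omega=\curl\mathbf u$, and let a dot denote the material derivative. With $\dot{\mathbf u}=\rho^{-1}(\nabla F+\mu\nabla^\perp\omega)$, we have
\begin{gather*}
\dot F=\divv\dot{\mathbf u}-\partial_iu^j\partial_ju^i+\gamma\rho^\gamma\divv\mathbf u,\qquad \dot\omega=\curl\dot{\mathbf u}-\omega\divv\mathbf u,\\
\dot\rho=-\rho(F+\rho^\gamma).
\end{gather*}
Suppose that $\rho,F,\omega$ are bounded in $C^{j,1/2}(\mathcal A)$ for every $\mathcal A$, uniformly in time. Then $\mathbf u$ is bounded in $C^{j+1,1/2}$. The first two equations form a parabolic system in divergence form, so interior Schauder estimates bound $F$ and $\omega$ in $C^{j+1,1/2}$. Particle paths through $\mathcal A$ stay in a compact annulus, so the third equation gives the same bound for $\rho$. By induction all space derivatives are bounded, and the equations then bound the time derivatives.

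Translate the singular point to $\mathbf x_0$, and choose $r_1$ with $B_{4r_1}(\mathbf x_0)\subset\mathbb R^2_+$. Let $\chi\in C_c^\infty(B_{3r_1}(\mathbf x_0))$ satisfy $0\le\chi\le1$ and $\chi=1$ on $B_{2r_1}(\mathbf x_0)$. Put $\mathbf u^\chi=\chi\mathbf u$. On $[-T,0)$, let $\rho^\chi$ solve the continuity equation with velocity $\mathbf u^\chi$ and initial value $\chi\rho(-T)+(1-\chi)\tilde\rho$.

The velocity is bounded outside $B_{r_1}(\mathbf x_0)$. So for small $T$, no particle enters this ball from outside $B_{2r_1}(\mathbf x_0)$. Thus $(\rho^\chi,\mathbf u^\chi)=(\rho,\mathbf u)$ on $B_{r_1}(\mathbf x_0)$, and $(\rho^\chi,\mathbf u^\chi)=(\tilde\rho,0)$ outside $B_{3r_1}(\mathbf x_0)$.

Between these balls, $\rho^\chi$ is bounded below and all derivatives are bounded up to $t=0$. Define $\mathbf f_{\rm ext}$ there by the momentum equation, and set it equal to zero elsewhere. It extends to a function in $C_c^\infty(\mathbb R^2_+\times\mathbb R)$ that vanishes near $\mathbf x_0$. Shifting time by $T$ completes the proof. \qed

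\end{document}
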